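\documentclass[12pt]{amsart}
\usepackage{amssymb}

\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\secref}[1]{\S\ref{#1}}
\newcommand{\defeq}{\overset{\operatorname{\scriptstyle def.}}{=}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fC}{{\mathfrak C}}
\newcommand{\fT}{{\mathfrak T}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
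\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Stable envelopes for singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct stable envelopes, a coassociative coproduct on
  convolution algebras and solutions of the Yang-Baxter equation for
  singular symplectic varieties with torus actions. No symplectic
  resolution is needed. We give a closed formula for the $R$-matrices,
  and recover equivariant intersection cohomology from them.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let a torus $A$ act on a nonsingular symplectic variety $Y$. Maulik
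and Okounkov \cite{MO} attached to each chamber $\fC$ in the Lie
algebra of $A$ a map from the equivariant cohomology of $Y^A$ to that
of $Y$, the {\it stable envelope}. It gives $R$-matrices, and for
quiver varieties it gives the Yangian together with its coproduct.

Nakajima \cite{Na-II} studied this coproduct by perverse sheaves. For
a quiver variety $\pi\colon\M\to\M_0$, the hyperbolic restriction of
$\pi_*\cC_\M$ has a filtration, and each splitting $c$ defines a
homomorphism $\Delta_c$ of convolution algebras. The stable envelope
is one of these splittings. He kept the others in view of spaces, such
as instanton moduli spaces for general groups, where there is no
symplectic resolution and no choice seemed to be preferred. Our aim is
to show that singular spaces also have a preferred choice, and that it
yields the coproduct and the $R$-matrices.

The difficulty is the following. Each chamber has its own hyperbolic
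restriction functor $\Phi_\fC$ \cite{Braden}. If $Y$ is nonsingular,
all of them send the constant sheaf to the constant sheaf of $Y^A$,
which is therefore a common source of all stable envelopes. If $Y$ is
singular, no common source is given. One can still compare $\Phi_\fC$
and $\Phi_{\fC'}$ by localization. This was done for the affine
Grassmannian in \cite{BF,GR}, and for Uhlenbeck spaces in
\cite[\S7]{BFN}, \cite{Na-lect}. But these works use features of the
particular spaces, such as the geometric Satake correspondence or
Heisenberg algebra actions, to turn the comparison maps into operators
on a single space. In another direction, stable envelopes were
extended to critical loci in symmetric GIT quotients in
\cite{COZZ1,COZZ2}.

We work with an arbitrary Poisson variety $X$ with finitely many
symplectic leaves, on which a torus $T\supset A$ scales the symplectic
forms by a nontrivial character $\hbar$. Our common source is the
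sheaf of vanishing cycles of a generic component $\mu_\xi$ of the
moment map. For a perverse sheaf $\cF$, constructible along the
leaves, we have a canonical isomorphism
\begin{equation*}
  \Phi_\fC\cF \cong \phi_{\mu_\xi}\cF
\end{equation*}
for {\it all\/} chambers $\fC$ and one and the same $\xi$
(\thmref{thm:main}). From it we obtain the following results.
\begin{itemize}
\item The intersection cohomology of any equivariant projective
  partial symplectic resolution $Y\to X$ has a canonical stable
  envelope (\thmref{thm:stab}). It is that of \cite{MO} if $Y$ is
  nonsingular.
\item Convolution algebras have a canonical coproduct, which is
  coassociative, and cocommutative modulo $\hbar$
  (\thmref{thm:coproduct}).
\item Each wall has an $R$-matrix. These are congruent to $1$ modulo
  $\hbar$ and satisfy the Yang-Baxter equation (\thmref{thm:YB}). They
  are given by a resolvent on a Hamiltonian reduction
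  (\thmref{thm:resolvent}).
\item For conical $X$, the $R$-matrices determine the equivariant
  intersection cohomology (Theorems~\ref{thm:lattice},
  \ref{thm:HC}). At an isolated fixed point, the local intersection
  cohomology is determined by one filtration for each wall
  (\thmref{thm:local}).
\end{itemize}
They apply, for example, to all conical symplectic singularities and
their $\mathbb Q$-factorial terminalizations, to Coulomb branches, and
to Uhlenbeck spaces for all groups.

The idea that hyperbolic restrictions on a Poisson variety are related
to vanishing cycles is due to Finkelberg and Kubrak
\cite[Conjecture~4.1]{FK}, who considered the microlocalization at an
isolated fixed point. The Euler characteristic argument in
\secref{subsec:vanishing} goes back to Evens and Mirkovi\'c \cite{EM}.
For us it is essential to allow fixed loci of positive dimension, as
both the coproduct and the Yang-Baxter equation pass through fixed
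loci of subtori.

Let us also say what is not done. We treat cohomology only, not
$K$-theory. We do not describe the convolution algebras by generators
and relations. And our stable envelope requires that the direct image
to an affine variety be perverse. This holds for partial symplectic
resolutions and for quiver varieties, but \cite{MO} allows a more
general proper morphism when $Y$ is nonsingular.

\subsection*{Notations}

Varieties are complex, reduced and quasi-projective. They need not be
irreducible or normal. Sheaves have coefficients in $\C$, and all
functors are derived. Let $D_T(X)$ denote the equivariant
constructible derived category \cite{BL}, and $\Ext^\bullet_T$ its
graded Hom. For a connected group, equivariant perverse sheaves form a
full subcategory of the category of perverse sheaves. We use this
without further mention. If $X$ is nonsingular, $\cC_X$ is the
constant perverse sheaf. Characters of $T$ are regarded as elements of
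$H^2_T(\mathrm{pt})$.

For a locally closed subset $z\colon Z\to X$ we set
$\Gamma_Z = z_*z^!$. For a regular function $f$ we set
\begin{equation*}
  \phi_f\cF \defeq (\Gamma_{\{\re f\ge 0\}}\cF)|_{f^{-1}(0)}.
\end{equation*}
This is the vanishing cycle functor, normalized to be exact for the
perverse $t$-structure \cite[Ex.~VIII.13, Cor.~10.3.13]{KS}. The cone
of $(\phi_f\cF)_x\to\cF_x$ is the cohomology of the Milnor fiber at
$x$ with coefficients in $\cF$.

\section{Hamiltonian varieties}

In this section we introduce the varieties and the sheaves which we
use.

\subsection{Setting}

A Poisson variety has {\it finitely many leaves\/} if it is a finite
disjoint union of nonsingular connected locally closed subvarieties
$S$, the leaves, such that the ideal of $\overline S$ is a Poisson
ideal and the induced bracket on $S$ is nondegenerate.

We fix a torus $T$ and a nontrivial character $\hbar$. Let $T_0$ be
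the identity component of its kernel. We fix a subtorus
$A\subset T_0$ with Lie algebra $\fa$, and a splitting
$T = A\times T'$.

A {\it Hamiltonian variety\/} is a Poisson variety $X$ with finitely
many leaves, together with a $T$-action and a morphism
$\mu\colon X\to\fa^*$, such that
\begin{itemize}
\item[(a)] $X$ is a $T$-stable locally closed subvariety of $\PP(E)$
  for a representation $E$ of $T$,
\item[(b)] $T$ preserves the leaves and scales their symplectic forms
  by $\hbar$,
\item[(c)] $\mu(tx) = \hbar(t)\mu(x)$, and $\{\mu_\xi,\cdot\}$ is the
  vector field generated by $\xi\in\fa$, where
  $\mu_\xi = \langle\mu,\xi\rangle$.
\end{itemize}
By (a), $X$ is covered by $T$-stable affine open subsets.

The main example is a {\it symplectic variety\/} in the sense of
\cite{Beauville}, i.e., a normal variety with a symplectic form
$\omega$ on its regular locus which extends to a resolution, on which
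$T$ acts scaling $\omega$ by $\hbar$. By \cite[Th.~2.3,
2.5]{Kaledin} it has finitely many leaves, and the normalization of
the closure of each leaf is again a symplectic variety. Condition (a)
is Sumihiro's theorem. For (c), take $e\in\operatorname{Lie}T$ with
$\hbar(e) = 1$. Then
\begin{equation}\label{eq:exact}
  \omega = d\vartheta, \qquad \vartheta\defeq\iota_e\omega.
\end{equation}
As $\vartheta$ is $A$-invariant, $\iota_\xi\vartheta$ is a Hamiltonian
for $\xi$ up to sign. It extends to $X$ by normality. Quiver varieties
\cite{BS} and Coulomb branches \cite{Bellamy} are symplectic
varieties. For Uhlenbeck spaces see \cite[\S3]{FK}.

\subsection{Fixed points}

A {\it root\/} is a nonzero difference of two weights of $A$ in $E$.
Kernels of roots are {\it walls}. They divide $\fa_{\mathbb R}$ into
{\it chambers}. We say $\xi\in\fa$ is {\it regular\/} if no root
vanishes on it. The zero locus of its vector field is then $X^A$. It
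does no harm to add finitely many walls, and we do so when several
varieties are involved.

For a chamber $\fC$ and a connected component $F$ of $X^A$, let
\begin{equation*}
  X_F^+ \defeq \{x\in X\mid \lim_{t\to0}\sigma(t)x\in F\},
\end{equation*}
where $\sigma$ is any cocharacter in $\fC$. It is locally closed. Let
$X^+ = X^+_\fC$ be the disjoint union of these varieties, and let
$X^- = X^+_{-\fC}$. We have morphisms
\begin{equation*}
  i\colon X^A\to X,\qquad j\colon X^+\to X,\qquad p\colon X^+\to X^A,
\end{equation*}
where $p$ takes the limit. If $X$ is affine, $j$ is a closed embedding
and $X^+\cap X^- = X^A$.

\begin{Lemma}\label{lem:fixed}
  Let $B\subset A$ be a subtorus. Then $X^B$ is a Hamiltonian variety,
  whose leaves are the connected components of the varieties $S^B$. We
  have $\mu_\xi|_{X^B} = 0$ for $\xi\in\operatorname{Lie}B$.
\end{Lemma}

\begin{proof}
  Each $S^B$ is a symplectic submanifold of $S$. We may assume that
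  $X$ is affine, so that every function on $X^B$ is the restriction of
  a $B$-invariant function $h$. The Hamiltonian vector field of $h$ is
  $B$-invariant. Hence it is tangent to $S^B$, where it is the
  Hamiltonian vector field of $h|_{S^B}$. Therefore the bracket of
  invariant functions descends to $X^B$, with the stated leaves and
  with the moment map $\mu|_{X^B}$.

  If $\xi\in\operatorname{Lie}B$, then $d\mu_\xi$ vanishes on $S^B$.
  So $\mu_\xi(X^B)$ is a finite subset of $\C$. It is stable under
  $\hbar(T) = \C^*$, hence contained in $\{0\}$.
\end{proof}

In particular $X^B$ is also a Hamiltonian variety for
$A/B\subset T/B$. (For (a), twist each $B$-weight space of $E$ by a
character of $T$.)

\subsection{Sheaves constructible along leaves}

We say a constructible complex is {\it leafwise\/} if its cohomology
sheaves are locally constant on each leaf. Let $P(X)$ be the category
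of $T$-equivariant leafwise perverse sheaves.

\begin{Lemma}\label{lem:flow}
  Let $\cF$ be leafwise, and let $\xi$ be regular.

  \textup{(1)} The Verdier dual of $\cF$ is leafwise, and so is its
  direct image under a proper Poisson morphism to a variety with
  finitely many leaves. The $IC$ complex of the closure of a leaf is
  leafwise.

  \textup{(2)} A point outside $X^A$ has an analytic neighborhood
  $U\times\Omega$, with $\Omega$ a disk, on which $\mu_\xi$ is the
  second projection and $\cF$ is a pull-back from $U$.

  \textup{(3)} The complex $\phi_{\mu_\xi}\cF$ is supported on $X^A$,
  and is leafwise there.
\end{Lemma}

\begin{proof}
  Consider a local holomorphic vector field preserving the ideals of
  all $\overline S$, for example a multiple of a Hamiltonian vector
  field. Extend it to an ambient manifold. Taylor's formula shows that
  the flow preserves each $\overline S$. As Hamiltonian flows are
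  locally transitive on each leaf, $\overline S$ is a union of leaves.
  Hence the flows preserve the leaves.

  Given Hamiltonian vector fields $v_1,\dots,v_m$ near $x$, we define
  \begin{equation*}
    \psi\colon U\times\Omega^m\to X,\qquad
    \psi(y,t) = \exp(t_1v_1)\cdots\exp(t_mv_m)y,
  \end{equation*}
  for a small neighborhood $U$ of $x$ and a small disk $\Omega$. The
  cohomology sheaves of $\psi^*\cF$ are constant along $\Omega^m$, so
  \begin{equation}\label{eq:flow}
    \psi^*\cF\cong\operatorname{pr}_U^*\cF
  \end{equation}
  by \cite[Prop.~2.7.8]{KS}. Conversely, if \eqref{eq:flow} holds for
  vector fields which form a basis of the tangent space of the leaf at
  $x$, the cohomology sheaves of $\cF$ are constant on the leaf near
  $x$. Note that $(y,t)\mapsto(\psi(y,t),t)$ is an open embedding.
  Thus $\psi$ is locally a projection with nonsingular fiber.

  (1) The $IC$ complex satisfies \eqref{eq:flow}, and this property is
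  preserved by the duality. If $\pi$ is proper and Poisson, the flow
  of a function $h$ lifts to the flow of $\pi^*h$ near the fiber. So
  \eqref{eq:flow} passes to the direct image by base change.

  (2) The vector field of $\xi$ is nonzero at the point. Hence there
  is $h$ with $\{\mu_\xi,h\}\neq0$ there. The vector field
  $v = \{\cdot,h\}/\{\mu_\xi,h\}$ satisfies $v\mu_\xi = 1$, and its
  flow gives the product decomposition. As the flow preserves the
  leaves, $\cF$ is a pull-back.

  (3) The first assertion follows from (2). The tangent space of a
  leaf of $X^A$ is spanned by Hamiltonian vector fields of
  $A$-invariant functions. Their flows preserve $\mu_\xi$ and $X^A$.
  Applying $\phi_{\mu_\xi}$ to \eqref{eq:flow}, we get the second
  assertion.
\end{proof}

The next lemma is a variant of the semismallness of symplectic
resolutions \cite{Kaledin}.

\begin{Lemma}\label{lem:semismall}
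  Let $\pi\colon Y\to X$ be a $T$-equivariant projective Poisson
  morphism of Hamiltonian varieties. If $Y$ is a symplectic variety,
  $\pi_*$ sends $P(Y)$ to $P(X)$.
\end{Lemma}

\begin{proof}
  Let $S'\subset Y$, $S\subset X$ be leaves, $x\in S$, and let $K$ be
  an irreducible component of $\pi^{-1}(x)\cap S'$. Take a
  $T$-equivariant projective resolution of $\overline{S'}$ which is an
  isomorphism over $S'$. The symplectic form of $S'$ extends to it,
  and is $d\vartheta$ as in \eqref{eq:exact}. The closure of $K$ in
  the resolution is projective. Since a holomorphic $1$-form on a
  nonsingular projective variety is closed, $K$ is isotropic.

  Take functions $h_k$ restricting to coordinates of $S$ at $x$. At a
  point of $K$ the Hamiltonian vector fields of the $\pi^*h_k$ span a
  symplectic subspace of dimension $\dim S$, which is orthogonal to
  $K$. Therefore $2\dim K\le\dim S'-\dim S$. For $\cG\in P(Y)$ we
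  conclude that $H^k_c(\pi^{-1}(x)\cap S',\cG) = 0$ for $k>-\dim S$.
  This is the support condition for $\pi_*\cG$. The cosupport
  condition follows by the duality and \lemref{lem:flow}(1).
\end{proof}

\section{Hyperbolic restriction}

In this section we identify the hyperbolic restrictions for different
chambers.

\subsection{Review of \cite{Braden}}

Let $\Phi_\fC\defeq p_*j^!$. We use the following facts on
$A$-equivariant complexes. They reduce to the case of a linear
representation, so the normality of $X$ is not needed.
\begin{itemize}
\item[(H1)] For $\cK$ on $X^+$, the restriction
  $p_*\cK\to\cK|_{X^A}$ is an isomorphism. In particular
  $\Phi_\fC\cF|_F = (\Gamma_{X^+_F}\cF)|_F$.
\item[(H2)] Let $X$ be affine. By adjunction, a morphism
  $\Gamma_{X^+}\cF\to\cF|_{X^-}$ is induced from a unique morphism
  $i^*\Gamma_{X^+}\cF\to i^!(\cF|_{X^-})$. For the natural morphism
  through $\cF$, the latter is an isomorphism \cite[Th.~1]{Braden}.
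\item[(H3)] The stalks of $\cF$ and $\Phi_\fC\cF$ at a fixed point
  have the same Euler characteristic \cite[Prop.~3]{Braden}.
\end{itemize}

For $\cF\in D_T(X)$, the inclusions $F\subset X_F^+\subset X$ give
morphisms
\begin{equation*}
  i^!\cF\xrightarrow{\lambda_\fC}\Phi_\fC\cF
  \xrightarrow{\kappa_\fC}i^*\cF
\end{equation*}
in $D_T(X^A)$, whose composite is independent of $\fC$.

Let $\Sigma\subset H_T^*(\mathrm{pt})$ be the multiplicative set
generated by the characters which are nontrivial on $A$. An element of
$\Sigma$ kills $H_T^*(X\setminus X^A)$, since $X\setminus X^A$ is
covered by open sets carrying invertible functions of such weights.
The cones of $\lambda_\fC$, $\kappa_\fC$ come from complexes on
$X\setminus X^A$. Hence $\lambda_\fC$, $\kappa_\fC$ become
isomorphisms when $\Sigma$ is inverted.

On the other hand, for equivariant perverse sheaves on $X^A$ we have
\begin{equation}\label{eq:poly}
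  \Ext_T^\bullet(\cP,\cP') =
  \Ext_{T'}^\bullet(\cP,\cP')\otimes\C[\fa],
\end{equation}
and similarly for cohomology groups. Looking at leading terms in
$\fa$, we see that these modules have no $\Sigma$-torsion. The same
statements hold for $T_0$. We thus get

\begin{Lemma}\label{lem:rigid}
  Suppose that $\cP$ and $\Phi_\fC\cF$ are equivariant perverse
  sheaves on $X^A$. Then a morphism $g\colon\cP\to\Phi_\fC\cF$ is
  determined by the morphism $\kappa_\fC\circ g$ in $D_{T_0}(X^A)$.
\end{Lemma}

Note also that the kernel of $\Ext^\bullet_T\to\Ext^\bullet_{T_0}$ is
$\hbar\Ext^\bullet_T$ by the Gysin sequence. So two morphisms in $D_T$
agree in $D_{T_0}$ if and only if they are congruent modulo $\hbar$.

\subsection{Vanishing cycles}\label{subsec:vanishing}

Let $f$ be an $A$-invariant regular function which vanishes on $X^A$.
Then it vanishes on $X^+_\fC$ for every $\fC$. The inclusions
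$X_F^+\subset\{\re f\ge0\}$ give
\begin{equation*}
  \theta_\fC\colon\Phi_\fC\cF\to(\phi_f\cF)|_{X^A}.
\end{equation*}
The following does not involve the Poisson structure.

\begin{Proposition}\label{prop:vanishing}
  Suppose that $\cF$ is $A$-equivariant and $\phi_f\cF$ is supported
  on $X^A$. Then $\theta_\fC$ is an isomorphism for every $\fC$.
\end{Proposition}

It can also be deduced from the commutation of hyperbolic restriction
with nearby cycles \cite{Richarz}. We give a direct argument.

\begin{proof}
  The question is local on $X^A$, so we may assume that $X$ is a
  closed subvariety of a representation of $A$. As $\phi_f$ is exact,
  the hypothesis passes to the perverse cohomology sheaves of $\cF$.
  So we may also assume that $\cF$ is perverse.

  Since $f$ vanishes on both $X^+$ and $X^-$, the natural morphism in
  (H2) factors as
  \begin{equation*}
    \Gamma_{X^+}\cF\to\phi_f\cF\to\cF|_{X^-}.
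  \end{equation*}
  The middle term is supported on $X^A$. Hence the isomorphism in (H2)
  factors as
  \begin{equation*}
    i^*\Gamma_{X^+}\cF\xrightarrow{\theta_\fC}\phi_f\cF
    \to i^!(\cF|_{X^-}).
  \end{equation*}
  Thus $\theta_\fC$ is a split monomorphism, and
  $\phi_f\cF\cong\Phi_\fC\cF\oplus\cK$. The complex $\cK$ is perverse,
  being a direct summand of a perverse sheaf.

  Let $x\in X^A$. Take a cocharacter $\sigma\in\fC$ and a hermitian
  metric invariant under $\sigma(S^1)$. The Milnor fiber
  \begin{equation*}
    M = \{y\in X\mid |y-x|\le\varepsilon,\ f(y) = -\delta\},
    \qquad 0<\delta\ll\varepsilon\ll1,
  \end{equation*}
  is preserved by this circle and contains no fixed point. The
  semialgebraic sets $M_n = \{y\in M\mid\chi(\cF_y) = n\}$ are also
  preserved, so $\chi_c(M_n) = 0$. Hence
  $\chi(M,\cF) = \sum_n n\chi_c(M_n) = 0$. Together with (H3) this gives
  \begin{equation*}
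    \chi((\phi_f\cF)_x) = \chi(\cF_x) = \chi((\Phi_\fC\cF)_x).
  \end{equation*}
  So all stalks of $\cK$ have Euler characteristic $0$. A nonzero
  perverse sheaf is a shifted nonzero local system on a nonempty open
  subset of its support. Therefore $\cK = 0$.
\end{proof}

Now let $X$ be a Hamiltonian variety. We take a regular $\xi$ and set
\begin{equation*}
  \Phi\cF\defeq\phi_{\mu_\xi}\cF
\end{equation*}
for a leafwise complex $\cF$. It is a complex on $X^A$ by
\lemref{lem:flow}.

\begin{Theorem}\label{thm:main}
  \textup{(1)} For a leafwise $\cF\in D_T(X)$, the morphism
  $\theta_\fC\colon\Phi_\fC\cF\to\Phi\cF$ is an isomorphism for every
  chamber. In particular $\Phi_\fC$ and $\Phi$ are isomorphic exact
  functors $P(X)\to P(X^A)$.

  \textup{(2)} Let $\cF\in P(X)$. The morphisms
  $\theta_\fC\circ\lambda_\fC$ and $\kappa_\fC\circ\theta_\fC^{-1}$
  are independent of $\fC$ modulo $\hbar$.

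  \textup{(3)} For $\cF\in P(X)$, the isomorphism
  $g = \theta_{\fC'}^{-1}\circ\theta_\fC$ is the only morphism
  $\Phi_\fC\cF\to\Phi_{\fC'}\cF$ with
  $\kappa_{\fC'}\circ g\equiv\kappa_\fC$ modulo $\hbar$. In particular
  it is independent of $\xi$.
\end{Theorem}

\begin{proof}
  (1) \propref{prop:vanishing} applies by Lemmas~\ref{lem:fixed} and
  \ref{lem:flow}(3). If $\cF\in P(X)$, then $\Phi\cF$ is perverse and
  leafwise, while $\Phi_\fC\cF$ is $T$-equivariant.

  (2) The set $\{\re\mu_\xi\ge0\}$ is preserved by $T_0$. Hence $\Phi$
  and $\theta_\fC$ are defined on the $T_0$-equivariant category.
  There the two morphisms are induced by the inclusions
  $X^A\subset\{\re\mu_\xi\ge0\}\subset X$, which do not involve $\fC$.

  (3) This follows from (2) and \lemref{lem:rigid}.
\end{proof}

From now on we identify $\Phi_\fC\cF$ with $\Phi\cF$ for
$\cF\in P(X)$. Thus $\lambda_\fC$, $\kappa_\fC$ are morphisms in
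$D_T(X^A)$ to and from $\Phi\cF$. We write $\lambda$, $\kappa$ for
their common images in $D_{T_0}(X^A)$. Remark that $T$ does {\it
not\/} preserve $\{\re\mu_\xi\ge0\}$. This is why $\kappa_\fC$ itself
depends on $\fC$.

The sheaf $\Phi(IC(X))$ is semisimple by \cite[Th.~2]{Braden}. It
replaces the constant sheaf of the fixed locus, and is different from
$IC(X^A)$ in general.

\begin{Remark}
  Apply (1), for $-\fC$, to the extension by zero of $\cC_S$. By (H2)
  the stalk at $x$ is $H_c^{*+\dim S}(p^{-1}(x)\cap S)$. Therefore
  \begin{equation*}
    2\dim(p^{-1}(x)\cap S)\le\dim S-\dim S^0,
  \end{equation*}
  where $S^0$ is the leaf of $X^A$ through $x$. So the hyperbolic
  semismallness, proved in \cite{MV} for the affine Grassmannian and
  in \cite{BFN} for Uhlenbeck spaces, holds for every Hamiltonian
  variety.
\end{Remark}

\subsection{Restriction in stages}\label{subsec:stages}

Let $B\subset A$ be a subtorus. We have the functors
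\begin{equation*}
  \Phi^B\colon P(X)\to P(X^B),\qquad
  \Phi^{A/B}\colon P(X^B)\to P(X^A).
\end{equation*}
Let $\sigma$ be a regular cocharacter of $B$, and $\tau$ a regular
cocharacter of $A$. Let $\fC$ be the chamber containing
$N\sigma+\tau$ for large $N$. We use the subscript $\sigma$ for
objects attached to the action of $B$ on $X$, and $\tau$ for those
attached to the action of $A$ on $X^B$.

\begin{Proposition}\label{prop:stages}
  There is an isomorphism $\Phi\cong\Phi^{A/B}\circ\Phi^B$ on $P(X)$,
  independent of $\sigma$ and $\tau$, under which
  \begin{equation*}
    \kappa_\fC = \kappa_\sigma\circ\kappa_\tau,\qquad
    \lambda_\fC = \lambda_\tau\circ\lambda_\sigma.
  \end{equation*}
\end{Proposition}

Here $\kappa_\sigma$ is $*$-restricted, and $\lambda_\sigma$ is
$!$-restricted, from $X^B$ to $X^A$.

\begin{proof}
  In $\PP(E)$ the limit under $N\sigma+\tau$ is obtained by taking the
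  limit first under $\sigma$ and then under $\tau$. If a point and its
  final limit are in $X$, so is the intermediate limit, as $X$ is an
  invariant open subset of its closure. Thus
  $X^+_\fC = X^+_\sigma\times_{X^B}(X^B)^+_\tau$. Base change gives an
  isomorphism $\Phi_\fC\cong\Phi_\tau\circ\Phi_\sigma$ of functors on
  $D_T(X)$. Under (H1) it is induced by the natural morphism
  \begin{equation*}
    (\Gamma_Z\cK)|_{X^B}\to\Gamma_{Z\cap X^B}(\cK|_{X^B}),
    \qquad Z = X^+_\fC,\quad \cK = \Gamma_{X^+_\sigma}\cF,
  \end{equation*}
  near each component of $X^A$. This morphism commutes with
  enlargement of supports, which gives the two formulas.

  We thus have an isomorphism $\Phi^{A/B}\Phi^B\cF\to\Phi\cF$ for each
  $(\sigma,\tau)$. Its composite with $\kappa$ is the image of
  $\kappa_\sigma\circ\kappa_\tau$ in $D_{T_0}(X^A)$. This does not
  depend on $(\sigma,\tau)$ by \thmref{thm:main}(2). We conclude by
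  \lemref{lem:rigid}.
\end{proof}

\section{Coproduct}

In this section we define the stable envelope and the coproduct.

\subsection{Stable envelope}\label{subsec:stab}

Let $\pi\colon Y\to X$ be a $T$-equivariant projective Poisson
morphism of Hamiltonian varieties, compatible with the moment maps,
with $X$ affine. We take $\cG\in P(Y)$ such that $\cF\defeq\pi_*\cG$
is perverse. If $Y$ is a symplectic variety, any $\cG$ will do by
\lemref{lem:semismall}. The main example is $\cG = IC(Y)$ for a
partial symplectic resolution $Y$ of $X$.

Let $\pi^A\colon Y^A\to X^A$ be the restriction of $\pi$. Vanishing
cycles commute with proper direct images, and $\phi_{\mu_\xi}\cG$ is
supported on $Y^A$. Hence we have the base change isomorphism
\begin{equation*}
  \beta\colon\Phi\cF\xrightarrow{\cong}\pi^A_*\Phi\cG
  = \bigoplus_F\pi^A_*(\Phi\cG|_F),
\end{equation*}
where $F$ runs over the connected components of $Y^A$. We define the
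{\it stable envelope\/} by
\begin{equation*}
  \Stab_\fC\defeq(\beta\circ\theta_\fC)^{-1}\colon
  \pi^A_*\Phi\cG\xrightarrow{\cong}p_*j^!\pi_*\cG.
\end{equation*}
It is an isomorphism of perverse sheaves, hence is $T$-equivariant.
Let $\fT = \pi^{-1}(X^+)$. For a quiver variety this is the tensor
product variety of \cite{Na-II}. Taking cohomology, we get
\begin{equation}\label{eq:stab}
  \Stab_\fC\colon H^*_T(Y^A,\Phi\cG)\xrightarrow{\cong}
  H_T^*(Y,\Gamma_\fT\cG)\to H^*_T(Y,\cG).
\end{equation}

As $\pi$ is proper, $\fT$ is the union of the attracting sets $Y_F^+$.
For a set $I$ of components, let $\fT_I = \bigcup_{F\in I}Y^+_F$. We
say $I$ is {\it closed\/} if $\fT_I$ is closed. Using the weights of a
cocharacter in $\fC$ on the ambient representation, we order the
components so that all initial segments are closed. For a closed $I$
we set
\begin{equation*}
  \cF_I\defeq p_*\pi_*\Gamma_{\fT_I}\cG = i^*\pi_*\Gamma_{\fT_I}\cG.
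\end{equation*}
It maps naturally to $\Phi_\fC\cF$. If $F\in I$ and both $I$ and
$I\setminus\{F\}$ are closed, we have a distinguished triangle
\begin{equation}\label{eq:triangle}
  \cF_{I\setminus\{F\}}\to\cF_I\to\pi^A_*(\Phi_\fC\cG|_F)
  \xrightarrow{+1}.
\end{equation}

\begin{Theorem}\label{thm:stab}
  \textup{(1)} For a closed $I$, the complex $\cF_I$ is a perverse
  subsheaf of $\Phi_\fC\cF$, and is the image of
  $\bigoplus_{F\in I}\pi^A_*(\Phi\cG|_F)$ under $\Stab_\fC$. On the
  third term of \eqref{eq:triangle}, $\Stab_\fC$ induces the
  identification $\theta_\fC^{-1}$ for $\cG$.

  \textup{(2)} The composite
  \begin{equation*}
    \pi^A_*\Phi\cG\xrightarrow{\Stab_\fC}\Phi_\fC\cF
    \xrightarrow{\kappa_\fC}i^*\pi_*\cG\to\pi^A_*(\cG|_{Y^A})
  \end{equation*}
  is equal to $\pi^A_*(\kappa)$ in $D_{T_0}(X^A)$. In particular its
  components between distinct $F$, $F'$ are divisible by $\hbar$. No
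  other morphism $\pi^A_*\Phi\cG\to\Phi_\fC\cF$ gives this composite.

  \textup{(3)} If $Y$ is nonsingular and $\cG = \cC_Y$, then
  \eqref{eq:stab} is the stable envelope of \cite{MO}.
\end{Theorem}

\begin{proof}
  (1) The $F$-component of
  $\cF_I\to\Phi_\fC\cF\xrightarrow{\beta\theta_\fC}\pi^A_*\Phi\cG$ is
  the composite
  \begin{equation*}
    i^*\pi_*\Gamma_{\fT_I}\cG\to
    \pi^A_*\bigl((\Gamma_{\fT_I}\cG)|_F\bigr)\to
    \pi^A_*(\Phi\cG|_F)
  \end{equation*}
  of the restriction to $F$ and the enlargement of supports. If
  $F\notin I$, the middle term vanishes, since $F$ is disjoint from
  the closed set $\fT_I$. Suppose that $F\in I$ and $I\setminus\{F\}$
  is closed. Then $\fT_I$ coincides with $Y_F^+$ near $F$. By (H1) the
  first arrow is the one in \eqref{eq:triangle}, and the second is
  $\pi^A_*(\theta_\fC)$, an isomorphism. This applies to the last
  element $F$ of $I$. By induction on $\#I$, we see that $\cF_I$ maps
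  isomorphically to $\bigoplus_{F\in I}\pi^A_*(\Phi\cG|_F)$. All
  assertions follow.

  (2) In $D_{T_0}$ the morphism $\kappa_\fC\circ\theta_\fC^{-1}$
  forgets the support condition $\re\mu_\xi\ge0$. This commutes with
  the restriction to $Y^A$, which gives the formula. The last arrow
  becomes an isomorphism when $\Sigma$ is inverted, as its cone comes
  from $Y\setminus Y^A$. So the uniqueness follows as in
  \lemref{lem:rigid}.

  (3) We have $\Phi_\fC\cC_Y = \cC_{Y^A}$ by the Thom isomorphism, and
  $\kappa_\fC$ is the Euler class $e(N_-)$ of the repelling part of
  the normal bundle. We take this class as the polarization. By
  \cite[Th.~3.3.4]{MO} the stable envelope of
  $\gamma\in H^*_{T/A}(F)$ is characterized by three properties. It is
  supported on the smallest closed $\fT_I$ containing $F$. Its
  restriction to $F$ is $e(N_-)\gamma$. Its restriction to $F'\neq F$
  has degree less than $\frac12\codim F'$ as a polynomial on $\fa$.
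  The first two hold by (1). By (2), the restriction to $F'$ is given
  by $\hbar$ times an element of
  \begin{equation*}
    \Ext_T^{\codim F'-2}(\pi^A_*\cC_F,\pi^A_*\cC_{F'}).
  \end{equation*}
  Both sheaves are perverse, so they have no Ext in negative degrees.
  Hence the third property follows from \eqref{eq:poly}.
\end{proof}

For quiver varieties, (1) is the condition imposed on the class $c$ in
\cite[\S3]{Na-II}, and (2) singles out one such class. Note that no
deformation of $Y$ has been used.

\subsection{Coassociativity}

For any Hamiltonian variety $X$ and $\cF\in P(X)$, we define the
{\it convolution algebra\/} by
$\cA(\cF)\defeq\Ext^\bullet_T(\cF,\cF)$. The functor $\Phi_\fC$ is
defined on the whole of $D_T(X)$. So we get a homomorphism of graded
algebras
\begin{equation*}
  \Delta_\fC\colon\cA(\cF)\to\cA(\Phi\cF),\qquad
  \Delta_\fC(u)\defeq\theta_\fC\circ\Phi_\fC(u)\circ\theta_\fC^{-1}.
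\end{equation*}
In the setting of \secref{subsec:stab} we identify its target with
$\cA(\pi^A_*\Phi\cG)$ by $\beta$. If $Y$ is nonsingular and
$\cG = \cC_Y$, it is a homomorphism
\begin{equation*}
  H_*^T(Y\times_XY)\to H_*^T(Y^A\times_{X^A}Y^A)
\end{equation*}
by \cite[\S8.6]{CG}. For quiver varieties it is $\Delta_c$ of
\cite{Na-II} with $c = \Stab_\fC$.

\begin{Theorem}\label{thm:coproduct}
  \textup{(1)} Let $B$, $\sigma$, $\tau$, $\fC$ be as in
  \secref{subsec:stages}. Then
  $\Delta_\fC = \Delta_\tau\circ\Delta_\sigma$. In the setting of
  \secref{subsec:stab} we also have
  \begin{equation*}
    \Stab_\fC = \Phi_\tau(\Stab_\sigma)\circ\Stab_\tau.
  \end{equation*}

  \textup{(2)} $\Delta_\fC(u)\equiv\Delta_{\fC'}(u)$ modulo $\hbar$
  for any two chambers.
\end{Theorem}

Here $\Stab_\tau$ is attached to $Y^B\to X^B$ and $\Phi^B\cG$, whose
direct image $\Phi^B\cF$ is perverse.

\begin{proof}
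  (1) The isomorphism of \propref{prop:stages} comes from an
  isomorphism $\Phi_\fC\cong\Phi_\tau\circ\Phi_\sigma$ on $D_T(X)$.
  This gives the first formula. For the second, we compose its right
  hand side with $\kappa_\fC = \kappa_\sigma\circ\kappa_\tau$. By the
  naturality of $\kappa_\tau$ we get
  \begin{equation*}
    (\kappa_\sigma\circ\Stab_\sigma)|_{X^A}\circ
    (\kappa_\tau\circ\Stab_\tau).
  \end{equation*}
  We restrict it to $Y^A$ through $Y^B$ and apply
  \thmref{thm:stab}(2) to each factor. In $D_{T_0}(X^A)$ the result is
  the direct image of $\kappa_\sigma\circ\kappa_\tau$ for $\cG$, which
  is $\pi^A_*(\kappa)$. We conclude by the uniqueness in
  \thmref{thm:stab}(2).

  (2) In $D_{T_0}(X^A)$ both sides are $\phi_{\mu_\xi}(u)$, by the
  naturality of $\theta_\fC$.
\end{proof}

For a quiver variety with a framing $W^1\oplus W^2\oplus W^3$, the two
ways of bracketing correspond to two subtori $B$. By (1) they give the
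same homomorphism. This is the coassociativity. Opposite chambers
correspond to opposite coproducts, so (2) is the cocommutativity
modulo $\hbar$.

\section{$R$-matrices}

In this section we compare the coproducts for different chambers.

\subsection{Yang-Baxter equation}

Let $X$ be a Hamiltonian variety and $\cF\in P(X)$. We define
\begin{equation*}
  R_{\fC',\fC}\defeq\kappa_{\fC'}^{-1}\circ\kappa_\fC
  = \lambda_{\fC'}\circ\lambda_\fC^{-1}
  \in\cA(\Phi\cF)[\Sigma^{-1}].
\end{equation*}
It has degree $0$. In the setting of \secref{subsec:stab} it acts on
the localized cohomology by $\Stab_{\fC'}^{-1}\circ\Stab_\fC$, for the
maps \eqref{eq:stab}. Since
$\kappa_\fC\circ\Delta_\fC(u) = i^*(u)\circ\kappa_\fC$, we have
\begin{equation*}
  R_{\fC',\fC}\,\Delta_\fC(u) = \Delta_{\fC'}(u)\,R_{\fC',\fC}.
\end{equation*}

For a root $\alpha$, let $B_\alpha\subset A$ be the identity component
of its kernel, and let $\cF^\alpha\defeq\Phi^{B_\alpha}\cF$. On
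$X^{B_\alpha}$ there are only two attracting sets, corresponding to
$\pm\alpha>0$. We define
\begin{equation*}
  R_\alpha\defeq\kappa_-^{-1}\circ\kappa_+
\end{equation*}
for $\cF^\alpha$. It is an element of $\cA(\Phi\cF)[\Sigma^{-1}]$ by
\propref{prop:stages}.

\begin{Theorem}\label{thm:YB}
  \textup{(1)} $R_\alpha$ depends on $\fa$ only through $\alpha$. Its
  expansion at $\alpha = \infty$ has the form
  \begin{equation*}
    R_\alpha = 1+\hbar\sum_{k\ge0}r_{\alpha,k}\,\alpha^{-k-1},\qquad
    r_{\alpha,k}\in\Ext_{T'}^{2k}(\Phi\cF,\Phi\cF).
  \end{equation*}

  \textup{(2)} Suppose that $\fC$, $\fC'$ are adjacent along the wall
  of $\alpha$, and $\alpha>0$ on $\fC$. Then
  $R_{\fC',\fC} = R_\alpha$.

  \textup{(3)} Take a face of codimension $2$ of a chamber $\fC$. Let
  $\alpha_1,\dots,\alpha_m$ be roots, positive on $\fC$, defining the
  walls through the face in the order in which they are met when we go
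  around it from $\fC$. Then
  \begin{equation*}
    R_{\alpha_m}\cdots R_{\alpha_2}R_{\alpha_1}
    = R_{\alpha_1}R_{\alpha_2}\cdots R_{\alpha_m}.
  \end{equation*}
\end{Theorem}

For walls of type $A_2$ this is the Yang-Baxter equation with spectral
parameters, and for type $B_2$ it is the reflection equation.

\begin{proof}
  (1) The perverse sheaf $\cF^\alpha$ is $T/B_\alpha$-equivariant, so
  $R_\alpha$ is already defined for this torus. It thus lies in a
  localization of $\Ext^\bullet_{T'}(\Phi\cF,\Phi\cF)[\alpha]$ by
  linear forms in which $\alpha$ appears, and can be expanded in
  $\alpha^{-1}$. By \thmref{thm:main}(2), $R_\alpha-1$ is $\hbar$
  times an element of degree $-2$. The coefficient of $\alpha^{-k-1}$
  in this element lies in $\Ext^{2k}_{T'}$. It vanishes for $k<0$, as
  $\Phi\cF$ is perverse.

  (2) Take a cocharacter $\sigma$ in the interior of the common face.
  It is a regular cocharacter of $B_\alpha$. By \propref{prop:stages}
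  we have $\kappa_\fC = \kappa_\sigma\circ\kappa_+$ and
  $\kappa_{\fC'} = \kappa_\sigma\circ\kappa_-$, under one
  identification which does not depend on $\sigma$. The factor
  $\kappa_\sigma$ cancels.

  (3) There are two ways around the face from $\fC$ to the chamber
  opposite to it. They cross the same walls in opposite orders, always
  from the positive side to the negative side. Now apply (2).
\end{proof}

\subsection{A closed formula}

By definition, $R_\alpha$ is an $R$-matrix for a torus of rank one. So
let us assume $A = \C^*$, with the standard character $a$, and let
$R = \kappa_-^{-1}\circ\kappa_+$. We also assume that $X$ is affine.
We set
\begin{equation*}
  H'\defeq H^*_{T'}(X^A,\Phi\cF),\qquad
  N\defeq H^*_T(X^+\setminus X^A,\cF).
\end{equation*}
Let $X^\circ = X\setminus X^-$. The quotient
$(\mu^{-1}(0)\cap X^\circ)/A$ is the Hamiltonian reduction of $X$ with
the positive stability condition. It contains $(X^+\setminus X^A)/A$,
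which is projective over $X^A$. Thus $N$ is the $T'$-equivariant
cohomology of this subvariety, with coefficients induced by $\cF$. Let
$L\colon N\to N$ be the multiplication by $a$, i.e., by the first
Chern class of the tautological line bundle.

We define $b\colon H'\to N$ of degree $-2$. By \lemref{lem:flow}(2)
the pull-back under $\mu$ of the Thom class of $0\in\C$ gives an
isomorphism $\cF|_{\mu^{-1}(0)}[-2]\cong\Gamma_{\mu^{-1}(0)}\cF$ over
$X^\circ$. Then $b$ is the composite
\begin{multline*}
  H'\subset H'[a] = H^*_T(X,\Gamma_{X^+}\cF)\to
  H^*_T(X^\circ,\Gamma_{\mu^{-1}(0)}\cF)\\
  \cong H_T^{*-2}(\mu^{-1}(0)\cap X^\circ,\cF)\to N.
\end{multline*}
In other words, we push an attracting cycle down to the Hamiltonian
reduction, and intersect it there with the reduced attracting set.

Next we define $\res\colon N\to H'$ of degree $2$. By (H1), and (H2)
for the negative chamber, $\kappa_-$ is the first map in the long
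exact sequence of the pair $(X^+,X^+\setminus X^A)$. It is injective,
as $H'[a]$ has no $\Sigma$-torsion. So we have an exact sequence
\begin{equation*}
  0\to H'[a]\xrightarrow{\kappa_-}H_T^*(X^+,\cF)\to N\to0.
\end{equation*}
For $\bar y\in N$ take a lift $y$, and let $\res(\bar y)$ be the
coefficient of $a^{-1}$ in the expansion of $\kappa_-^{-1}y$ at
$a = \infty$. It does not depend on the lift. For nonsingular $X$ and
$\cF = \cC_X$, it is up to sign the integration along the fibers of
$(X^+\setminus X^A)/A\to X^A$, as in the residue formula of
\cite{Kalkman}.

\begin{Theorem}\label{thm:resolvent}
  The action of $R$ on $H'$ is given by
  \begin{equation*}
    R = 1+\hbar\,\res\circ(a-L)^{-1}\circ b,
  \end{equation*}
  where $(a-L)^{-1} = \sum_{k\ge0}L^ka^{-k-1}$. In particular the
  classical $r$-matrix acts by $\res\circ b$.
\end{Theorem}

\begin{proof}
  Let $v\in H'$ and $y = \kappa_+v$, so that $Rv = \kappa_-^{-1}y$. By
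  \thmref{thm:YB}(1) the polynomial part of $Rv$ is $v$. For $k\ge0$,
  its coefficient of $a^{-k-1}$ is the coefficient of $a^{-1}$ in
  $\kappa_-^{-1}(a^ky)$, which is $\res(L^k\bar y)$.

  The class $\bar y$ is obtained from $v$ by forgetting the support
  and restricting to $X^+\setminus X^A$. This factors through
  $\Gamma_{\mu^{-1}(0)}\cF\to\cF|_{\mu^{-1}(0)}$ on $X^\circ$. Under
  the Thom isomorphism, the latter is the multiplication by the
  equivariant Euler class of the target of $\mu$, which is $\hbar$.
  Hence $\bar y = \hbar\,b(v)$.
\end{proof}

For example, let $X = \C^{2n}$ with weights $a+w_k$, $\hbar-a-w_k$.
The reduction is $T^*\PP^{n-1}$ and $N = H^*_{T'}(\PP^{n-1})$. The
theorem gives the partial fraction expansion of
$R = \prod_k(a+w_k-\hbar)/(a+w_k)$.

\section{Intersection cohomology in terms of $R$-matrices}

In this section $X$ is {\it conical}. That is, it is an irreducible
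closed subvariety of a representation $E$ of $T$, and there is a
cocharacter of $T$ on which all weights of $E$ are positive. We use
the embedding $X\subset\PP(E\oplus\C)$. Let $i_o$ be the inclusion of
the origin $o$. We take $\cF = IC(X)$, or $\pi_*IC(Y)$ as in
\secref{subsec:stab}, and set
\begin{equation*}
  \cH\defeq H_T^*(i_o^!\cF) = H^*_{T,c}(X,\cF),\qquad
  \cV\defeq H^*_T(i_o^!\Phi\cF).
\end{equation*}
Since $i_o^!$ does not lower weights and $H_c^*$ does not raise them,
the group $H^*(i_o^!\cF) = H^*_c(X,\cF)$ is pure. Therefore $\cH$ is a
free $H_T^*(\mathrm{pt})$-module, and similarly for any subtorus.

We recover this free module from its localizations, following the
method of \cite{CS}. It was applied to hyperbolic restrictions in
\cite{GR,BFN}. For slices in the affine Grassmannian, the results
below correspond to those of \cite{GR} and to the generalized
Harish-Chandra and Chevalley isomorphisms of \cite{KNV}.

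\subsection{Equivariant intersection cohomology}

Let $\alpha_1,\dots,\alpha_m$ be roots, positive on $\fC$, defining
the walls crossed successively by a generic segment from $\fC$ to
$-\fC$.

\begin{Theorem}\label{thm:lattice}
  The map $\lambda_\fC$ gives an isomorphism
  \begin{equation*}
    \cH\cong
    \{v\in\cV\mid R_{\alpha_m}\cdots R_{\alpha_1}v\in\cV\}.
  \end{equation*}
\end{Theorem}

\begin{proof}
  Let $E^\pm$ be the sum of the weight spaces which are positive on
  $\pm\fC$, and let $e_\pm\in\Sigma$ be their Euler classes. We have
  $p^{-1}(o) = X\cap E^+$. By base change $\lambda_\fC$ is the natural
  map
  \begin{equation*}
    H^*_T(X,\Gamma_{\{o\}}\cF)\to H^*_T(X,\Gamma_{X\cap E^+}\cF).
  \end{equation*}
  As $e_+$ vanishes in $H^*_T(E^+\setminus\{o\})$, this map becomes an
  isomorphism when $e_+$ is inverted. In particular it is injective.
  Similarly $\lambda_{-\fC}$ becomes an isomorphism when $e_-$ is
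  inverted.

  By \thmref{thm:YB}(2) the product of the $R$-matrices is
  $\lambda_{-\fC}\circ\lambda_\fC^{-1}$. So the image of $\cH$ is
  contained in the right hand side. Conversely, if $v$ is in the right
  hand side, then $\lambda_\fC^{-1}v$ lies in
  $\cH[e_+^{-1}]\cap\cH[e_-^{-1}]$. As $X$ is conical, two
  proportional weights of $E$ have a positive ratio. Hence $e_+$ and
  $e_-$ are coprime. Since $\cH$ is free, the intersection is $\cH$.
\end{proof}

Suppose further that $A$ is a maximal torus of a connected semisimple
group $G$, that $E$, $X$, $\cF$ are $G\times T'$-equivariant, and that
$G$ preserves the bracket. Let $W$ be the Weyl group. A representative
of $w\in W$ carries $\Phi_\fC\cF$, $\kappa_\fC$, $\lambda_\fC$ to the
corresponding objects for $w\fC$. It respects our identifications by
\thmref{thm:main}(3). Therefore $W$ acts on $\cV$, and
$w\circ\lambda_\fC = \lambda_{w\fC}\circ w$. It follows that
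\begin{equation*}
  w\star v\defeq R_{\fC,w\fC}(wv)
  = \lambda_\fC\,w\,\lambda_\fC^{-1}v
\end{equation*}
is an action of $W$ on $\cV[\Sigma^{-1}]$. It is an analog of the
dynamical Weyl group in \cite{BF}.

\begin{Theorem}\label{thm:HC}
  The map $\lambda_\fC$ gives an isomorphism
  \begin{equation*}
    H^*_{G\times T',c}(X,\cF)\cong
    \{v\in\cV\mid \text{$w\star v = v$ for all $w\in W$}\}.
  \end{equation*}
\end{Theorem}

\begin{proof}
  The left hand side is $\cH^W$, and it maps injectively to the right
  hand side. If $v$ is in the right hand side, then
  $\lambda_\fC^{-1}v$ is $W$-invariant and lies in $\cH[e_+^{-1}]$.
  Hence it lies in $\cH[(we_+)^{-1}]$ for every $w$. A common factor
  of all $we_+$ would give a weight of $E$ which is positive on
  $w\sigma$ for all $w$, where $\sigma\in\fC$. This is impossible, as
  $\sum_w w\sigma = 0$. So $\lambda_\fC^{-1}v\in\cH$.
\end{proof}

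\subsection{Local intersection cohomology}

We no longer assume a $G$-action, but suppose $X^A = \{o\}$. Then
$V\defeq\Phi\cF$ is a finite dimensional vector space, placed in
degree $0$. For a root $\alpha$ we consider the map
\begin{equation*}
  \lambda\colon H^*_{A/B_\alpha}(i_o^!\cF^\alpha)\to V[\alpha].
\end{equation*}
Its image is a graded submodule. So it is
$\bigoplus_k V^\alpha_k\alpha^k$ for an increasing filtration
$V^\alpha_0\subset V^\alpha_1\subset\cdots$ of $V$.

\begin{Theorem}\label{thm:local}
  We have an isomorphism of graded $\C[\fa]$-modules
  \begin{equation*}
    H_A^*(i_o^!\cF)\cong\bigcap_\alpha\Bigl(\sum_{k\ge0}
    V^\alpha_k\otimes\alpha^k\C[\fa]\Bigr)\subset V\otimes\C[\fa].
  \end{equation*}
  In particular the right hand side is free, and the number of its
  generators of polynomial degree $k$ is $\dim H^{2k}(i_o^!\cF)$.
\end{Theorem}

\begin{proof}
  The map $\lambda\colon H_A^*(i_o^!\cF)\to V\otimes\C[\fa]$ becomes
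  an isomorphism when the roots are inverted, and its source is free.
  So it is injective. By \propref{prop:stages} it factors through
  \begin{equation*}
    H_A^*(i_o^!\cF^\alpha) =
    H^*_{A/B_\alpha}(i_o^!\cF^\alpha)\otimes_{\C[\alpha]}\C[\fa],
  \end{equation*}
  whose image is the term indexed by $\alpha$. Here we use that
  $\lambda$ is independent of the chamber, so that we may take one
  adjacent to the wall of $\alpha$. The map
  $H_A^*(i_o^!\cF)\to H_A^*(i_o^!\cF^\alpha)$ becomes an isomorphism
  when the characters nontrivial on $B_\alpha$ are inverted. None of
  them is proportional to $\alpha$. Hence an element of the
  intersection lies in the localization of $H_A^*(i_o^!\cF)$ at every
  prime ideal of height one. A free module is the intersection of
  these localizations.
\end{proof}

Let us check the theorems on a known case. Let $X$ be the nilpotent
cone of a semisimple Lie algebra, with $T' = \C^*$ acting by dilation,
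and let $\cF$ be the Springer sheaf. For a root $\alpha$ of the Lie
algebra, $X^{B_\alpha}$ is $\C^2/\{\pm1\}$, and $\cF^\alpha$ is a sum
of skyscraper sheaves and shifted constant sheaves. On the former,
$R_\alpha$ and the reflection $s_\alpha$ act by $1$. On the latter we
have $\kappa_+ = \hbar-\alpha$ and $\kappa_- = -\hbar-\alpha$ up to a
common scalar, the sign being fixed by \thmref{thm:main}(2). So
$s_\alpha$ acts there by $-1$. Thus
\begin{equation*}
  R_\alpha = \frac{\alpha+\hbar s_\alpha}{\alpha+\hbar},
\end{equation*}
which is Yang's $R$-matrix for the root system. The module in
\thmref{thm:local} consists of the polynomial maps $P\colon\fa\to V$
such that $(1-s_\alpha)P$ is divisible by $\alpha$ for each $\alpha$,
where $s_\alpha$ acts only on $V$.

\end{document}
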